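\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\NN}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\op}{\mathrm{op}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Per}{Per}

\title{Geometric influences without coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

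\begin{abstract}
We extend the Gaussian forms of the theorems of Kahn--Kalai--Linial (KKL), Talagrand and Friedgut to settings with no distinguished coordinates. The Gaussian Poincar\'e inequality improves by a factor $\log(1/\kappa)$, where $\kappa$ is the largest correlation that the gradient can have with a Gaussian vector of the same second moments. An isoperimetric version holds as well. As a consequence, for every norm on $\R^n$ of Dvoretzky dimension $k$, a set of Gaussian measure $t$ with an irreducible symmetry group has boundary at least $ct(1-t)\sqrt{\log(n/k)}$ under enlargement by that norm, and this is tight. We deduce sharp thresholds for transitive events of correlated Gaussian vectors. We also prove a junta theorem for every norm. In particular, a function of a Gaussian matrix that is Lipschitz in the operator norm is determined up to a small additive error by a bounded number of matrix--vector products. The main step is that the gradient of a Gaussian chaos of degree $d$ always has correlation at least $C^{-d}$ with a Gaussian vector.
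\end{abstract}

\section{Introduction}

\begin{definition}\label{def:boundary}
Let $\gamma$ be the standard Gaussian measure on $\R^n$ and $|\cdot|$ the Euclidean norm. Let $\|\cdot\|$ be a nonzero seminorm with $\|x\|\le|x|$ for all $x$, and let $K$ be its unit ball. The \emph{boundary of a Borel set $A$ under enlargement by $K$} is
\[
\gamma_K^+(A):=\liminf_{r\downarrow0}\frac{\gamma(A+rK)-\gamma(A)}{r}.
\]
We put $k:=\E\|g\|^2$, where $g$ has law $\gamma$. When $\sup\|x\|/|x|=1$, this is the Dvoretzky dimension of $K$ up to a universal factor.
\end{definition}

Keller, Mossel and Sen \cite{KMS} studied the case of the cube $K=[-1,1]^n$. For a sufficiently regular set, $\gamma_K^+(A)$ is then the sum of the \emph{geometric influences} $I_i(A)=\int|\nu_i|\,d\sigma$, where $\sigma$ is the Gaussian surface measure on $\partial A$ and $\nu$ is the inner unit normal. Three central theorems on Boolean functions have counterparts in this setting. Here and below, $c$ and $C$ are positive universal constants, and $\|\cdot\|_p$ is an $L^p$ norm.
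\begin{enumerate}
\item[(1)] \emph{The KKL theorem} \cite{KKL}. If $\gamma(A)=t$ and $A$ is invariant under a transitive group of permutations of the coordinates, then $\gamma_K^+(A)\ge ct(1-t)\sqrt{\log n}$ \cite{KMS}.
\item[(2)] \emph{Talagrand's inequality} \cite{Tal}. In the averaged form of \cite{FS,BR}, it reads
\begin{equation}\label{eq:tal}
\Var f\le\frac{C\|\nabla f\|_2^2}{1+\log\bigl(\|\nabla f\|_2^2/\sum_i\|\partial_if\|_1^2\bigr)}.
\end{equation}
\item[(3)] \emph{Friedgut's theorem} \cite{Fri}. A set whose influences have a bounded sum nearly depends on boundedly many coordinates; see \cite{KMS,Bou}.
\end{enumerate}

All three rest on the sparsity of the gradient in a fixed basis. The authors of \cite{KMS} name nonproduct measures as the hardest direction for extending their work. For a correlated Gaussian vector, that problem amounts to replacing the cube by a general body $K$, and then there need not be any useful basis.

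For example, let $K$ be the unit ball of the operator norm on $N\times N$ matrices. A typical normal to a dilate of $K$ is $u\otimes v$, with $u,v$ independent and uniform on the sphere. By the Kahane--Khintchine inequality, every linear image of $u\otimes v$ has comparable $L^1$ and $L^2$ norms. So \eqref{eq:tal} gains nothing in any basis, and neither does its extension by Cordero-Erausquin and Ledoux \cite{CL} to decompositions of the identity.

In this paper we show that sparsity is not needed. It is enough that the distribution of the gradient be far from Gaussian, in the following sense.

\begin{definition}\label{def:kappa}
For a square-integrable random vector $Y$ in $\R^n$ and a positive semidefinite matrix $Q$, let
\[
\Gamma_Q(Y):=\sup\E|\ip YG|,
\]
where the supremum is over all couplings of $Y$ with a vector $G\sim N(0,Q)$. Write $Q(Y):=\E\,YY^T$. If $Y$ is not almost surely zero, its \emph{Gaussian correlation} is
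\[
\kappa(Y):=\Gamma_{Q(Y)}(Y)/\|Y\|_2^2\in(0,1].
\]
\end{definition}

Equivalently, $2(1-\kappa(Y))\|Y\|_2^2$ is the squared Wasserstein distance between $N(0,Q(Y))$ and the law of $Y$ multiplied by an independent random sign. The vector $u\otimes v$ above has $\kappa\le C/\sqrt N$.

We write $f_d$ for the component of $f$ in the $d$th Wiener chaos, that is, the degree $d$ part of its Hermite expansion. Our main results are the next two theorems.

\begin{theorem}\label{thm:var}
For every nonconstant $f\in W^{1,2}(\gamma)$,
\[
\Var f\le\frac{C\|\nabla f\|_2^2}{1+\log(1/\kappa(\nabla f))}.
\]
\end{theorem}

For a set $A$ of finite Gaussian perimeter $\Per(A)=\int d\sigma$, let $\nu_A$ be the normal at a random point of law $\sigma/\Per(A)$. Here $\sigma$ and $\nu$ live on the reduced boundary; see \cite{AFP}.

\begin{theorem}\label{thm:set}
Let $A$ have finite Gaussian perimeter and measure $t\in(0,1)$. Then
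\[
\Per(A)\ge ct(1-t)\sqrt{1+\log(1/\kappa(\nu_A))}.
\]
Moreover, $\|(1_A)_d\|_2^2\le e^{8d}(\Per(A)+2)\,\kappa(\nu_A)^{1/8}$ for all $d\ge1$.
\end{theorem}

The last bound is a rotation-invariant criterion for noise sensitivity, in the spirit of the Benjamini--Kalai--Schramm theorem \cite{BKS} and its Gaussian version \cite{KMS2}.

Every centered Gaussian vector is distributed as the gradient of a quadratic form $q$, and $\Var q=\frac12\|\nabla q\|_2^2$. So any condition on the law of the gradient that improves the Poincar\'e inequality must rule out Gaussian vectors. Among conditions given by a seminorm, ours is the weakest one that does so.

\begin{proposition}\label{prop:weakest}
Let $\NN$ be a seminorm on square-integrable random vectors in $\R^n$. Suppose that $\NN(Y)$ depends only on the law of $YY^T$, does not increase under conditional expectation, and is at most $\|Y\|_2$. If $\NN(G)\ge\beta\|G\|_2$ for all centered Gaussian $G$, where $\beta>0$, then
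\[
\kappa(Y)\le\frac3\beta\sqrt{\NN(Y)/\|Y\|_2}.
\]
\end{proposition}

Take $\NN(Y)^2=\sum_i\|Y_i\|_1^2$, where the $Y_i$ are the coordinates in any orthonormal basis, so that $\beta=\sqrt{2/\pi}$. Then Theorem~\ref{thm:var} gives \eqref{eq:tal}, and Theorem~\ref{thm:set} gives
\[
\Per(A)\ge ct(1-t)\sqrt{1+\log\bigl(\Per(A)^2/\textstyle\sum_iI_i(A)^2\bigr)}.
\]
This is a Gaussian counterpart of the inequality of Eldan and Gross \cite{EG}. It implies the bound $\max_iI_i(A)\ge ct(1-t)\sqrt{\log n}/n$ of \cite{KMS}.

We now turn to general $K$. Call a set or a function \emph{irreducible} if it is invariant under a group of orthogonal maps that has no invariant subspace other than $\{0\}$ and $\R^n$. The group need not preserve $K$.

\begin{theorem}[KKL theorem for all norms]\label{thm:kkl}
In the setting of Definition~\ref{def:boundary}, every irreducible Borel set $A$ of measure $t$ satisfies
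\[
\gamma_K^+(A)\ge ct(1-t)\sqrt{\log(en/k)}.
\]
Every irreducible function $f$ that is $1$-Lipschitz for $\|\cdot\|$ satisfies $\Var f\le C/\log(en/k)$.
\end{theorem}

The cube has $k\asymp\log n$, and $k=n$ for the Euclidean ball. Section~\ref{sec:tight} shows that the first bound is tight across the range between them. In earlier work on superconcentration in general normed spaces, Paouris and Valettas \cite{PV} and Tikhomirov \cite{Tik} treated the norm itself. They applied Talagrand's inequality in a suitable position and basis.

\begin{corollary}[Correlated Gaussian vectors]\label{cor:corr}
Let $X\sim N(0,\Sigma)$ in $\R^N$, with $\Sigma_{ii}=1$ for all $i$. Suppose that $\Sigma$ and a Borel set $A$ are invariant under one transitive group of permutations of the coordinates. Put $t=\PP(X\in A)$ and
\[
\Theta:=\sqrt{\log\Bigl(e+\frac{N}{\|\Sigma\|_\op\log 2N}\Bigr)}.
\]
Then
\[
\liminf_{r\downarrow0}\frac{\PP(X\in A+[-r,r]^N)-t}{r}\ge ct(1-t)\Theta.
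\]
If $A$ is also increasing and $0<\eps<1/2$, then the set of $\alpha$ with $\eps\le\PP(X+\alpha\mathbf 1\in A)\le1-\eps$ is an interval of length at most $C\log(1/\eps)/\Theta$.
\end{corollary}

Thus all such events have sharp thresholds as soon as the average of the $|\Sigma_{ij}|$ is $o(1/\log N)$. The factor $\log2N$ in $\Theta$ cannot be dropped. Rivera and Vanneuville \cite{RV} proved a nonproduct KKL theorem that needs no symmetry but loses a factor $\|\Sigma^{1/2}\|_{\infty\to\infty}$, which is large when correlations have long range. A threshold criterion for smooth, strongly correlated fields appears in \cite{MRV}.

For the analog of Friedgut's theorem, coordinates are replaced by \emph{linear queries} $x\mapsto\ip x\theta$. The queries are made in rounds, and those of one round may depend on the answers from earlier rounds.

\begin{theorem}[Junta theorem for all norms]\label{thm:junta}
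In the setting of Definition~\ref{def:boundary}, let $x$ have law $\gamma$, and let $0<\eps<1\le L$.
\begin{enumerate}
\item[(1)] If $f$ is $1$-Lipschitz for $\|\cdot\|$, then $f(x)$ can be computed with mean absolute error at most $\eps$ from $e^{C/\eps^2}k$ linear queries, made in at most $C/\eps^2$ rounds.
\item[(2)] If $\gamma_K^+(A)\le L$, then $1_A(x)$ can be computed with error probability at most $\eps$ from $e^{CL^2/\eps^2}k$ linear queries, made in at most $CL^2/\eps^2$ rounds.
\item[(3)] If $x$ is an $N\times N'$ matrix and $\|\cdot\|$ is the operator norm, the same conclusions hold with $e^{C/\eps^2}$, respectively $e^{CL^2/\eps^2}$, queries of the form $xv$ or $x^Tu$.
\end{enumerate}
\end{theorem}

The error in (1) is on the scale of the fluctuations of $f$. The junta theorems of \cite{DNOS,Nad} concern a different scale: they approximate a norm within a factor $1\pm\eps$, which is an additive error of order $\eps\sqrt k$.

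All of the above is derived from one fact about polynomials.

\begin{theorem}\label{thm:chaos}
If $p\ne0$ lies in the $d$th Wiener chaos, $d\ge1$, then $\kappa(\nabla p)\ge103^{-d}$.
\end{theorem}

No dimension-free bound holds for general vector-valued polynomials, as $g\otimes g'$ shows for independent Gaussian vectors $g,g'$. So the proof must use that $\nabla p$ is a gradient, and it does so through the symmetry of higher derivatives.

Two classical results suggested the statement, although neither is used. One is the theory of polynomials with degenerate Hessian, which goes back to Gordan and Noether \cite{GN}. The other is Mader's theorem \cite{Mad} that every graph has two vertices whose local connectivity equals the smaller of their degrees; it explains the case of tensor networks with large bonds. The use of the Gaussian width of a set of gradients as a measure of complexity comes from Eldan's work on large deviations \cite{Eld}.

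Two questions are left open.
\begin{itemize}
\item \emph{Other measures.} We treat the nonproduct problem of \cite{KMS} only for Gaussian measures. We do not know whether Theorem~\ref{thm:var} extends to all uniformly log-concave measures.
\item \emph{Large symmetry groups.} For matrices, the bound $\Var f\le C/\log N$ of Theorem~\ref{thm:kkl} is attained by $\max_{ij}|x_{ij}|$. It would be interesting to find the optimal bound for each pair of a norm and a group.
\end{itemize}

Section~\ref{sec:chaos} proves Theorem~\ref{thm:chaos}. Section~\ref{sec:general} passes to general functions and sets. Section~\ref{sec:sym} treats symmetric sets and tightness, and Section~\ref{sec:junta} proves the junta theorem. We first give an application.

\subsection{An application to spin glasses}

Consider the Sherrington--Kirkpatrick Hamiltonian $H_x(\omega)=N^{-1/2}\sum_{i<j}x_{ij}\omega_i\omega_j$ on $\{-1,1\}^N$, with $N\ge2$. Let $\Psi$ be any functional of the energy landscape that is $1$-Lipschitz for the supremum norm and invariant under the symmetries of the discrete cube. Then
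\begin{equation}\label{eq:sk}
\Var\Psi(H_x)\le CN/\log N.
\end{equation}
Indeed, take $n=\binom N2$ and $\|x\|=\sqrt{N/n}\,\max_\omega|H_x(\omega)|$. Then $\|x\|\le|x|$ and $k\le CN$. Sign changes act on the coordinates $x_{ij}$ by distinct characters, and permutations act on these coordinates transitively. So the action is irreducible, and Theorem~\ref{thm:kkl} applies to $\sqrt{N/n}\,\Psi(H_x)$.

Chatterjee \cite{Cha} obtained a bound of this order for the free energy, by estimating its Hermite coefficients. The bound \eqref{eq:sk} needs neither a formula nor convexity. It applies, for instance, to the mountain pass energy $\min_\pi\max_{\omega\in\pi}H_x(\omega)$, where $\pi$ ranges over paths that join antipodal configurations. All partial derivatives of this quantity have modulus $N^{-1/2}$ almost everywhere, so \eqref{eq:tal} gives only $CN$.

\section{The gradient of a Gaussian chaos}\label{sec:chaos}

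We start with the basic properties of $\Gamma_Q$. Let $\|y\|_*=\sup_{x\in K}\ip xy$, which lies in $[|y|,\infty]$. Put $\ell(Q)=(\E\|G\|^2)^{1/2}$ for $G\sim N(0,Q)$. We write $\preceq$ for the positive semidefinite order.

\begin{lemma}\label{lem:gamma}
\begin{enumerate}
\item[(i)] $\Gamma_Q$ is a seminorm, it does not increase under conditional expectation, and $\Gamma_Q(Y)\le\sqrt{\tr Q}\,\|Y\|_2$.
\item[(ii)] $\Gamma_{\lambda Q}=\sqrt\lambda\,\Gamma_Q$, and $\Gamma_Q\le\Gamma_{Q+Q'}\le\Gamma_Q+\Gamma_{Q'}$ for $Q'\succeq0$.
\item[(iii)] If $Y=Y'+Y''$ with $\E\|Y'\|_*<\infty$, then for every $\lambda>0$,
\[
\Gamma_Q(Y)\le\lambda\,\ell(Q)\,\E\|Y'\|_*+\sqrt{\tr Q}\,\bigl(\|Y''\|_2+2\lambda^{-1/2}\|Y\|_2\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Any coupling of a random vector $Z$ with $G$ can be realized with $G$ a function of $Z$ and of an independent uniform variable. Apply this to $Z=Y_1+Y_2$ and to $Z=\E[Y\mid\mathcal F]$. The triangle inequality and Jensen's inequality give the first two claims of (i). The third is Cauchy--Schwarz.

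In (ii), scaling is clear. For monotonicity, add an independent $N(0,Q')$ vector to $G$ and use Jensen's inequality. For subadditivity, extend the probability space so that a given $N(0,Q+Q')$ vector splits into summands of laws $N(0,Q)$ and $N(0,Q')$.

For (iii), on the event $\|G\|\le\lambda\ell(Q)$ we have $|\ip YG|\le\lambda\ell(Q)\|Y'\|_*+|Y''||G|$. The complement has probability at most $\lambda^{-2}$, so it contributes at most $\|Y\|_2\|G\|_4\lambda^{-1/2}$. Finally, $\E|G|^4\le3(\tr Q)^2$.
\end{proof}

\subsection{A weighted Khintchine inequality}

Let $\|\cdot\|_{S_1}$ be the trace norm. For a finite family $W=(W_k)$ of real $n\times n$ matrices, put
\[
\|W\|_\rc^2:=\max\Bigl\{\Bigl\|\sum_kW_kW_k^T\Bigr\|_\op,\ \Bigl\|\sum_kW_k^TW_k\Bigr\|_\op\Bigr\}.
\]
(In this section $k$ is only an index.) We use three known facts.

The first is the noncommutative Khintchine inequality of Lust-Piquard and Pisier \cite{LP}. For independent standard real Gaussians $h_k$,
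\begin{equation}\label{eq:nck}
\sum_k\tr(X_k^TW_k)\le2\|W\|_\rc\,\E\Bigl\|\sum_kh_kX_k\Bigr\|_{S_1}.
\end{equation}
The constant is $\sqrt2$ for complex Gaussians \cite[Theorem 2.1]{HM}, and passing to real ones costs another $\sqrt2$.

The second concerns the free group $\mathbb F$ with generators $s_k$. If $\Lambda_k$ is left translation by $s_k$ on $\ell^2(\mathbb F)$, then by \cite{HP},
\begin{equation}\label{eq:free}
\Bigl\|\sum_kW_k\otimes\Lambda_k\Bigr\|_\op\le2\|W\|_\rc.
\end{equation}

The third is Parrott's completion lemma \cite{Par}, in the explicit form of \cite{DKW}. Suppose the block operators $(X_{11}\ X_{12})$ and $\binom{X_{11}}{X_{21}}$ have norm less than $a$. Then the choice
\begin{equation}\label{eq:parrott}
X_{22}=-X_{21}(a^2-X_{11}^*X_{11})^{-1}X_{11}^*X_{12}
\end{equation}
gives a $2\times2$ block operator of norm at most $a$.

\begin{lemma}\label{lem:weighted}
Let $Y_k$ and $Z_k$ be real symmetric matrices with $\sum_kZ_k^2\preceq\rho$. Then
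\[
\sum_k\tr(Y_kZ_k)\le60\,\E\Bigl\|\rho^{1/2}\sum_kh_kY_k\Bigr\|_{S_1}.
\]
\end{lemma}

A natural approach is to split $Z_k$ into triangular parts in an eigenbasis of $\rho$. That loses a logarithm, because triangular truncation is unbounded. We instead complete one triangular part to a bounded family, as in Arveson's distance formula for nest algebras \cite{Arv}.

\begin{proof}
By continuity we may assume that $\rho$ is invertible. Round the eigenvalues of $\rho^{1/2}$ up to integer powers of $2$. This gives a matrix $b=\sum_r2^{-r}E_r$, where the $E_r$ are spectral projections of $\rho$, such that $\rho\preceq b^2\preceq4\rho$. Write $X_{rs}=E_rXE_s$ for the blocks of a matrix or operator $X$.

\emph{Step 1: there is a family $U$ with $\|U\|_\rc\le3$ and $(bU_k)_{rs}=(Z_k)_{rs}$ whenever $r\le s$.}

Fix $t$ and consider the corners $X_k=E_{\le t}b^{-1}Z_kE_{\ge t}$. They satisfy
\[
\sum_kX_kX_k^T\preceq E_{\le t}b^{-1}\rho\,b^{-1}E_{\le t}\preceq I,\qquad
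\sum_kX_k^TX_k\preceq4^tE_{\ge t}\,\rho\,E_{\ge t}\preceq I.
\]
Let $\mathbf X=\sum_kb^{-1}Z_k\otimes\Lambda_k$. By \eqref{eq:free}, every corner $(\mathbf X_{rs})_{r\le t\le s}$ has norm at most $2$.

We redefine the blocks of $\mathbf X$ below the diagonal, one block row at a time, so that the rows treated so far have joint norm less than $3$. The first block row is a corner and needs no change. Suppose the rows $r\le t$ have been treated. Let $X_{11}$ and $X_{12}$ be their parts in the columns $s>t$ and $s\le t$. Let $X_{21}$ be the part of row $t+1$ in the columns $s>t$. Then $(X_{11}\ X_{12})$ has norm less than $3$ by induction, and $\binom{X_{11}}{X_{21}}$ is an unchanged corner. Fill the rest of row $t+1$ by \eqref{eq:parrott}, with $a<3$ close to $3$.

The resulting operator $\mathbf U$ has norm less than $3$. It commutes with the right translations of $\mathbb F$, because $\mathbf X$ does and \eqref{eq:parrott} preserves this property. View $\mathbf U$ as a matrix indexed by $\mathbb F\times\mathbb F$ whose entries are $n\times n$ matrices. Then the entry $\mathbf U(w,w')$ depends only on $ww'^{-1}$. Set
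\[
U_k:=\mathbf U(s_k,e)=\mathbf U(e,s_k^{-1}),
\]
where $e$ is the identity of $\mathbb F$. The $U_k$ form part of a column of $\mathbf U$, and also part of a row. Hence $\|U\|_\rc\le3$. The blocks with $r\le s$ were not changed, which proves the claim.

\emph{Step 2: there is a family $W$ with $\|W\|_\rc\le15/2$ and $Z_k=bW_k+W_k^Tb$.}

Let $\Delta_mX=\sum_rE_rXE_{r+m}$ be the $m$th block diagonal of $X$. This map does not increase $\|\cdot\|_\rc$, since
\[
\sum_k(\Delta_mX_k)(\Delta_mX_k)^T\preceq\sum_rE_r\Bigl(\sum_kX_kX_k^T\Bigr)E_r,
\]
and similarly for the other product. Define
\[
W_k:=U_k-\tfrac12\Delta_0(U_k^T)-\sum_{m\ge1}2^{-m}\Delta_m(U_k^T).
\]
Then $\|W\|_\rc\le\frac52\|U\|_\rc$. For $r<s$ we have
\[
(bW_k)_{rs}=(Z_k)_{rs}-2^{-s}(U_k^T)_{rs},\qquad(W_k^Tb)_{rs}=2^{-s}(U_k^T)_{rs}.
\]
On the diagonal, $(U_k)_{rr}=2^r(Z_k)_{rr}$ is symmetric, so $(bW_k)_{rr}=\frac12(Z_k)_{rr}$. The identity $Z_k=bW_k+W_k^Tb$ therefore holds in the blocks with $r\le s$. Both sides are symmetric, so it holds in all blocks.

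Finally, by Step 2 and \eqref{eq:nck},
\[
\sum_k\tr(Y_kZ_k)=2\sum_k\tr\bigl((bY_k)^TW_k\bigr)\le30\,\E\Bigl\|b\sum_kh_kY_k\Bigr\|_{S_1}.
\]
The lemma follows, since $\|b\rho^{-1/2}\|_\op\le2$.
\end{proof}

\subsection{Random contractions of a symmetric tensor}

Let $g_2,\dots,g_d$ be independent vectors of law $\gamma$.

\begin{proposition}\label{prop:tensor}
Let $T$ be a symmetric tensor of order $d\ge2$ over $\R^n$. Let $M=T(\cdot,\cdot,g_3,\dots,g_d)$, a random symmetric matrix, and let $\rho=\E M^2$. Then
\[
\E\|\rho^{1/2}M\|_{S_1}\ge62^{-(d-2)}\tr\rho.
\]
\end{proposition}

An exponential loss is necessary. For $T=\sum_ie_i^{\otimes d}$, the left side equals $(2/\pi)^{(d-2)/2}\tr\rho$.

\begin{proof}
For $2\le m\le d$, put
\[
\rho_m:=\E[M^2\mid g_{m+1},\dots,g_d],\qquad\Phi_m:=\E\|\rho_m^{1/2}M\|_{S_1}.
\]
Since $\rho_2=M^2$, we have $\Phi_2=\tr\rho$. Since $\rho_d=\rho$, it suffices to prove $\Phi_m\le62\,\Phi_{m+1}$ for $m<d$.

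Write $h=g_{m+1}$, and condition on all the other $g_i$. Define the symmetric matrices
\begin{align*}
R_\alpha&:=T(\cdot,\cdot,e_{\alpha_1},\dots,e_{\alpha_{m-1}},g_{m+2},\dots,g_d),&&\alpha\in\{1,\dots,n\}^{m-1},\\
Y_k&:=T(\cdot,\cdot,e_k,g_3,\dots,g_m,g_{m+2},\dots,g_d),&&1\le k\le n.
\end{align*}
Let $V(h)$ be the matrix with columns $R_\alpha h$. Then
\[
\rho_m=V(h)V(h)^T,\qquad\rho_{m+1}=\E_hV(h)V(h)^T=\sum_\alpha R_\alpha^2.
\]
By the symmetry of $T$, the matrix $M=M(h)$ has two descriptions. Its $k$th column is $Y_kh$, and it also equals $\sum_kh_kY_k$.

We have $\|\rho_m^{1/2}M\|_{S_1}=\tr(M\rho_mM)^{1/2}=\|V(h)^TM(h)\|_{S_1}$. By the first description of $M$, the matrix $B:=\E_hV(h)^TM(h)$ has entries $B_{\alpha k}=\tr(R_\alpha Y_k)$. We bound the deviation from $B$ and the matrix $B$ separately.

For the deviation we use the standard decoupling argument (see \cite{AG}). Let $h'$ be an independent copy of $h$. The vectors $u=(h+h')/\sqrt2$ and $v=(h-h')/\sqrt2$ are independent with law $\gamma$, and
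\[
V(h)^TM(h)-V(h')^TM(h')=V(u)^TM(v)+V(v)^TM(u).
\]
Jensen's inequality and the concavity of $X\mapsto\tr X^{1/2}$ on positive semidefinite matrices give
\begin{equation}\label{eq:dev}
\E_h\|V(h)^TM(h)-B\|_{S_1}\le2\,\E\tr\bigl(M(v)V(u)V(u)^TM(v)\bigr)^{1/2}\le2\,\E_h\|\rho_{m+1}^{1/2}M(h)\|_{S_1}.
\end{equation}

Next, choose a matrix $O$ with $\|O\|_\op\le1$ and $\|B\|_{S_1}=\sum_{\alpha,k}O_{\alpha k}B_{\alpha k}$. Put $Z_k=\sum_\alpha O_{\alpha k}R_\alpha$. For every $y\in\R^n$,
\[
\sum_k|Z_ky|^2=\|V(y)O\|_\HS^2\le\|V(y)\|_\HS^2=\ip y{\rho_{m+1}y}.
\]
So $\sum_kZ_k^2\preceq\rho_{m+1}$. Lemma~\ref{lem:weighted} and the second description of $M$ give
\begin{equation}\label{eq:mean}
\|B\|_{S_1}=\sum_k\tr(Y_kZ_k)\le60\,\E_h\|\rho_{m+1}^{1/2}M(h)\|_{S_1}.
\end{equation}
Adding \eqref{eq:dev} and \eqref{eq:mean} and averaging over the other $g_i$ yields $\Phi_m\le62\,\Phi_{m+1}$.
\end{proof}

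\subsection{Proof of Theorem \ref{thm:chaos}}

If $d=1$, the gradient is constant and $\kappa=\sqrt{2/\pi}$. Let $j=d-1\ge1$, and let $T=\nabla^dp/\sqrt{j!}$, a constant symmetric tensor. For $q,q'$ in the $j$th chaos we have $\E qq'=\ip{\nabla^jq}{\nabla^jq'}/j!$. Hence, with $M$ and $\rho$ as in Proposition~\ref{prop:tensor}, $Q(\nabla p)=\rho$.

Since $\nabla p$ is a polynomial of degree $j$, averaging over independent signs gives
\[
\E_\eps\Bigl[\eps_2\cdots\eps_d\,\nabla p\Bigl(\frac{\eps_2g_2+\dots+\eps_dg_d}{\sqrt j}\Bigr)\Bigr]=\sqrt{j!/j^j}\;Mg_2.
\]
For each choice of signs, the argument of $\nabla p$ has law $\gamma$. By Lemma~\ref{lem:gamma}(i),
\[
\Gamma_\rho(\nabla p)\ge e^{-j/2}\,\Gamma_\rho(Mg_2).
\]

Choose an orthogonal matrix $O$, depending measurably on $M$, with $\tr(M\rho^{1/2}O)=\|\rho^{1/2}M\|_{S_1}$. Since $g_2$ is independent of $M$, the vector $G=\rho^{1/2}Og_2$ has law $N(0,\rho)$. Therefore
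\[
\Gamma_\rho(Mg_2)\ge\E\ip{Mg_2}G=\E\|\rho^{1/2}M\|_{S_1}\ge62^{-(d-2)}\|\nabla p\|_2^2.
\]
The theorem follows, because $62\sqrt e<103$. \qed

\section{Bounds on the variance and on the perimeter}\label{sec:general}

\subsection{Passing to a single chaos}

For $-1\le z\le1$, let $P_zY(x)=\E\,Y(zx+\sqrt{1-z^2}\,g)$. This operator multiplies the $j$th chaos component $Y_j$ of a vector field $Y$ by $z^j$. The next lemma uses analytic continuation in $z$, an idea familiar from Pisier's work on $K$-convexity \cite{Pis}.

\begin{lemma}\label{lem:proj}
Let $\NN$ be a seminorm on $L^2(\gamma;\R^n)$ such that $\NN(Y)\le a\|Y\|_2$ and $\NN(P_zY)\le\NN(Y)$ for all $Y$ and all $z\in[-1,1]$. Then
\[
\NN(Y_j)\le3^j\sqrt{a\|Y\|_2\,\NN(Y)}.
\]
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem there is a linear functional $\psi$ with $|\psi|\le\NN$ and $\psi(Y_j)=\NN(Y_j)$. Put $F(z)=\sum_i\psi(Y_i)z^i$. For suitable signs,
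\[
\sum_i|\psi(Y_i)|=\psi\Bigl(\sum_i\pm Y_i\Bigr)\le a\|Y\|_2.
\]
So $|F|\le a\|Y\|_2$ on the closed unit disc. On $[-1,1]$ we have the smaller bound $|F(z)|=|\psi(P_zY)|\le\NN(Y)$.

In either half-disc, the harmonic measure of the diameter seen from $z$ is $1-\frac2\pi|\arg\frac{1+z}{1-z}|$. For $|z|=1/3$ this is at least $1-\frac4\pi\arctan\frac13>\frac12$. Since $\log|F|$ is subharmonic, $|F|^2\le a\|Y\|_2\,\NN(Y)$ on that circle. Cauchy's estimate finishes the proof.
\end{proof}

\begin{lemma}\label{lem:level}
For $f\in W^{1,2}(\gamma)$ and $d\ge1$,
\[
\|f_d\|_2^2\le e^{6d}\,\Gamma_{Q(\nabla f)}(\nabla f)^{1/2}\,\|\nabla f\|_2.
\]
\end{lemma}

\begin{proof}
Let $Q=Q(\nabla f)$. We have $\nabla f_d=(\nabla f)_{d-1}$, and $Q(\nabla f_d)\preceq Q$ by orthogonality. By Theorem~\ref{thm:chaos} and Lemma~\ref{lem:gamma}(ii),
\[
\|f_d\|_2^2\le\|\nabla f_d\|_2^2\le103^d\,\Gamma_Q\bigl((\nabla f)_{d-1}\bigr).
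\]
The field $P_zY$ is a conditional expectation of a vector distributed as $Y$. So Lemma~\ref{lem:proj} applies to $\Gamma_Q$, with $a=\|\nabla f\|_2$. This gives the claim, since $3\cdot103<e^6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}]
Let $\kappa=\kappa(\nabla f)$. By the Poincar\'e inequality we may assume $\kappa\le1/e$. Put $D=\frac1{24}\log(1/\kappa)$. Use Lemma~\ref{lem:level} for $d\le D$, and the identity $\sum_dd\|f_d\|_2^2=\|\nabla f\|_2^2$ for $d>D$. This gives
\[
\Var f\le\Bigl(2e^{6D}\sqrt\kappa+\frac1D\Bigr)\|\nabla f\|_2^2=\Bigl(2\kappa^{1/4}+\frac{24}{\log(1/\kappa)}\Bigr)\|\nabla f\|_2^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weakest}]
Take any coupling of $Y$ with $G\sim N(0,Q(Y))$. After extending the probability space, write $G=Q(Y)^{1/2}g$. Let $s=\pm1$ be the sign of $\ip YG$, and put $W(g)=\E[sY\mid g]$. Then $\NN(W)\le\NN(Y)$ and $\|W\|_2\le\|Y\|_2$.

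The first chaos component $W_1$ is a centered Gaussian vector. By Lemma~\ref{lem:proj},
\[
\beta\|W_1\|_2\le\NN(W_1)\le3\sqrt{\|Y\|_2\,\NN(Y)}.
\]
On the other hand, $\E|\ip YG|=\E\ip WG=\E\ip{W_1}G\le\|W_1\|_2\|Y\|_2$. Combining the two bounds proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:set}}

Write $S=\Per(A)$, $\kappa=\kappa(\nu_A)$ and $u=P_{1/e}1_A$. Let $m(x,y)\ge0$ be the kernel of $P_{1/e}$ with respect to $\gamma$. It is symmetric and integrates to $1$ in each variable. Differentiating the Gaussian density in the definition of $u$ gives $|\nabla u|\le1$. Differentiating $1_A$ instead gives
\begin{equation}\label{eq:mehler}
\nabla u(x)=e^{-1}\int m(x,y)\nu(y)\,d\sigma(y).
\end{equation}

Let $w(x)=\int m(x,y)\,d\sigma(y)$, so that $\E w=S$. Fix $\lambda\ge1$ and put $Y=1_{\{w\le\lambda S\}}\nabla u$. By Markov's inequality, $\|\nabla u-Y\|_2^2\le1/\lambda$. The fields $Y$ and $\nabla u-Y$ have disjoint supports, so $Q(\nabla u)=Q(Y)+Q(\nabla u-Y)$. Lemma~\ref{lem:gamma} then gives
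\begin{equation}\label{eq:trunc}
\Gamma_{Q(\nabla u)}(\nabla u)\le\Gamma_{Q(Y)}(Y)+2\lambda^{-1/2}.
\end{equation}

We claim that
\begin{equation}\label{eq:compare}
Q(Y)\preceq\lambda S^2Q(\nu_A)\qquad\text{and}\qquad\Gamma_Q(Y)\le\lambda S\,\Gamma_Q(\nu_A)\ \text{ for every }Q.
\end{equation}
By \eqref{eq:mehler} and Cauchy--Schwarz, $\ip{Y(x)}\theta^2\le\lambda S\int m(x,y)\ip{\nu(y)}\theta^2d\sigma(y)$ for every $\theta$. Integrating in $x$ gives the first bound.

For the second, let $\PP$ be a coupling of $x\sim\gamma$ with $G\sim N(0,Q)$. Let $\pi$ be the $(y,G)$-marginal of the measure
\[
(\lambda S)^{-1}\,1_{\{w(x)\le\lambda S\}}\,m(x,y)\,d\sigma(y)\,d\PP(x,G).
\]
The two marginals of $\pi$ are dominated by $\sigma/S$ and by $N(0,Q)$. Adding the normalized product of the two remainders completes $\pi$ to a coupling of these laws. Hence
\[
\E|\ip YG|\le\lambda S\int|\ip{\nu(y)}G|\,d\pi\le\lambda S\,\Gamma_Q(\nu_A),
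\]
which proves \eqref{eq:compare}.

By \eqref{eq:compare} and Lemma~\ref{lem:gamma}(ii), the right side of \eqref{eq:trunc} is at most $\lambda^{3/2}S^2\kappa+2\lambda^{-1/2}$. For $\lambda=\kappa^{-1/2}$ this equals $(S^2+2)\kappa^{1/4}$. Since $(1_A)_d=e^du_d$, Lemma~\ref{lem:level} gives the second assertion of the theorem.

For high degrees we use Ledoux's inequality \cite{Led},
\[
\int_{A^c}P_{\cos\theta}1_A\,d\gamma\le\frac{\theta S}{\sqrt{2\pi}},\qquad0\le\theta\le\frac\pi2.
\]
Given $D>0$, take $\cos\theta=e^{-1/D}$, so that $\theta\le\sqrt{2/D}$. The left side is $\sum_d(1-e^{-d/D})\|(1_A)_d\|_2^2$. Therefore
\begin{equation}\label{eq:tail}
\sum_{d>D}\|(1_A)_d\|_2^2\le S/\sqrt D.
\end{equation}

Put $v=t(1-t)$ and $a=\log(1/\kappa)$. The Gaussian isoperimetric inequality gives $S\ge cv\sqrt{\log(8/v)}$. This proves the first assertion if $a\le1$ or $v\le8e^{-a/16}$. Otherwise take $D=a/128$. The bounds for low and high degrees give
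\[
v\le2(S+2)e^{-a/16}+\frac{12S}{\sqrt a}\le\frac v2+\frac{CS}{\sqrt a},
\]
so $S\ge cv\sqrt a$. \qed

\section{Boundaries of symmetric sets under general enlargements}\label{sec:sym}

We first compare $\gamma_K^+$ with the surface measure.

\begin{lemma}\label{lem:mink}
If $\gamma_K^+(A)<\infty$, then $A$ has finite Gaussian perimeter and $\int\|\nu\|_*\,d\sigma\le\gamma_K^+(A)$.
\end{lemma}

\begin{proof}
Let $\phi_r(x)=(1-r^{-1}\inf_{y\in A}\|x-y\|)_+$. Then $1_A\le\phi_r\le1_{A+rK}$, so $\phi_r\to1_A$ in $L^1(\gamma)$. Almost everywhere, $\|\nabla\phi_r\|_*\le1/r$, and $\nabla\phi_r$ vanishes outside $(A+rK)\setminus A$. For a smooth compactly supported field $V$ with values in $K$, it follows that
\[
\int\phi_r\bigl(\ip xV-\operatorname{div}V\bigr)\,d\gamma=\int\ip{\nabla\phi_r}V\,d\gamma\le\frac{\gamma(A+rK)-\gamma(A)}r.
\]
Letting $r\downarrow0$ gives $\int_A(\ip xV-\operatorname{div}V)\,d\gamma\le\gamma_K^+(A)$. Since $K$ contains the Euclidean ball, $A$ has finite perimeter, and the left side equals $\int\ip\nu V\,d\sigma$. Take the supremum over $V$.
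\end{proof}

The following bound needs no symmetry. The matrix $Q(\nu_A)$, which has trace $1$, plays the role of the normalized vector of influences.

\begin{proposition}\label{prop:aniso}
If $\gamma(A)=t\in(0,1)$ and $\gamma_K^+(A)<\infty$, then
\[
\gamma_K^+(A)\ge ct(1-t)\sqrt{\log\bigl(e/\ell(Q(\nu_A))\bigr)}.
\]
\end{proposition}

\begin{proof}
Let $\ell=\ell(Q(\nu_A))$ and $J=\E\|\nu_A\|_*$. By Lemma~\ref{lem:mink}, $1\le J<\infty$. So $\nu_A$ is orthogonal to the kernel of $\|\cdot\|$, and $0<\ell\le1$.

Lemma~\ref{lem:gamma}(iii), with $Y''=0$ and $\lambda=\ell^{-2/3}$, gives $\kappa(\nu_A)\le3J\ell^{1/3}$. Hence
\[
\log(e/\ell)\le1+3\log(3J)+3\log(1/\kappa(\nu_A))\le CJ^2\bigl(1+\log(1/\kappa(\nu_A))\bigr).
\]
Since $\gamma_K^+(A)\ge J\Per(A)$, the claim follows from Theorem~\ref{thm:set}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kkl}]
We may assume that $0<t<1$ and $\gamma_K^+(A)<\infty$. The eigenspaces of $Q(\nu_A)$ are invariant under the symmetry group of $A$, so $Q(\nu_A)=I/n$. Then $\ell(Q(\nu_A))=\sqrt{k/n}$, and Proposition~\ref{prop:aniso} gives the first assertion.

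For the second, let $a=\|\nabla f\|_2\le1$. If $a\le(k/n)^{1/4}$, the Poincar\'e inequality suffices. Otherwise note that $Q(\nabla f)=a^2I/n$ and $\|\nabla f\|_*\le1$. Hence
\[
\kappa(\nabla f)\le a^{-2}\ell(Q(\nabla f))=a^{-1}\sqrt{k/n}\le(k/n)^{1/4},
\]
and Theorem~\ref{thm:var} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:corr}]
Write $X=\Sigma^{1/2}g$, and put $\|x\|=\max_i|(\Sigma^{1/2}x)_i|$. The rows of $\Sigma^{1/2}$ are unit vectors, so $\|x\|\le|x|$. Let $A'=\{x:\Sigma^{1/2}x\in A\}$. The boundary in the statement is at least $\gamma_K^+(A')$. We may assume that this is finite and that $0<t<1$.

The group commutes with $\Sigma^{1/2}$, so it preserves $A'$ and commutes with $Q=Q(\nu_{A'})$. By transitivity, all diagonal entries of $\Sigma^{1/2}Q\Sigma^{1/2}$ equal $\tr(\Sigma Q)/N$, which is at most $\|\Sigma\|_\op/N$. The usual bound for a maximum of $N$ Gaussian variables gives
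\[
\ell(Q)^2\le\min\bigl\{1,\ C\|\Sigma\|_\op\log(2N)/N\bigr\}.
\]
Proposition~\ref{prop:aniso} now gives the first assertion.

If $A$ is increasing, then $A+[-r,r]^N=A-r\mathbf 1$. Let $F(\alpha)=\PP(X+\alpha\mathbf 1\in A)$, and apply the first assertion to the sets $A-\alpha\mathbf 1$. It shows that the nondecreasing function $\log(F/(1-F))$ has derivative at least $c\Theta$ almost everywhere on $\{0<F<1\}$. Integrating gives the second assertion.
\end{proof}

\subsection{Tightness}\label{sec:tight}

Let $n=jm$. Split $x$ into $m$ blocks $x^{(i)}\in\R^j$, and put $\|x\|=\max_i|x^{(i)}|$. Then $k\le C(j+\log2m)$, so $\log(en/k)\ge c\log(em)$. Choose $r_0$ so that $A=r_0K$ has measure $1/2$. This set is irreducible, since it is invariant under orthogonal maps of each block and permutations of the blocks. We claim that
\[
\gamma_K^+(A)\le C\sqrt{\log(em)}.
\]

Let $F$ be the distribution function of $|x^{(1)}|$. Then $\gamma_K^+(A)\le mF'(r_0)$ and $\frac1{2m}\le1-F(r_0)\le\frac1m$. Gaussian concentration gives $r_0\le\sqrt j+\sqrt{2\log2m}$. So on $[r_0,r_0+1]$,
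\[
(\log F')'(r)=\frac{j-1}r-r\ge-a,\qquad a:=2\sqrt{2\log2m}+3.
\]
Integrating over this interval gives $1-F(r_0)\ge F'(r_0)/(2a)$, which proves the claim. Thus the isoperimetric bound in Theorem~\ref{thm:kkl} is tight for all $j$ and $m$.

For $j=1$, both $\nu_A$ and the gradient of $\|x\|$ are uniform on $\{\pm e_i\}$. The independent coupling shows that $\kappa\ge c/\sqrt n$. Since $\Per(A)\le C\sqrt{\log(en)}$ and $\Var\|x\|\ge c/\log(en)$, Theorems~\ref{thm:var} and~\ref{thm:set} are tight.

In Corollary~\ref{cor:corr}, take $X_\omega=\ip g\omega/\sqrt j$ for $\omega\in\{-1,1\}^j$, with $g$ standard Gaussian in $\R^j$. Then $N=2^j$ and $N/\|\Sigma\|_\op=j\to\infty$. However, $\max_\omega X_\omega=j^{-1/2}\sum_i|g_i|$ satisfies a nondegenerate central limit theorem. So the event $\{\max_\omega X_\omega>0\}$ has a threshold of width bounded below, and the factor $\log2N$ is needed.

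Finally, the factor $k$ in Theorem~\ref{thm:junta} is needed, as $f(x)=|x|$ shows. After $n/2$ linear queries, $|x|$ still has conditional fluctuations of order $1$.

\section{The junta theorem}\label{sec:junta}

The plan is to approximate $f$ by a polynomial and to lower its degree by one in each round. In a round we query enough directions that the gradient in the remaining directions has small correlation with the corresponding Gaussian vector. Lemma~\ref{lem:level} then shows that nearly all of the top-degree part involves a queried direction.

At each stage, the algorithm knows the projection of $x$ onto $F^\perp$, for some subspace $F$ that is initially $\R^n$. By induction on the rounds, given the history $\HH$ of answers, the projection $\Pi_Fx$ is a standard Gaussian vector in $F$. With matrix--vector queries, $F$ always has the form $U\otimes V$. Here $U^\perp$ is spanned by the vectors $u$ for which $x^Tu$ is known, and $V^\perp$ by the vectors $v$ for which $xv$ is known.

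\begin{lemma}\label{lem:query}
Let $Q\succeq0$ have range in $F$, and let $0<\delta<1$. With at most $k/\delta^2$ linear queries, one can replace $F$ by a subspace $F'\subseteq F$ such that
\[
\ell(\Pi_{F'}Q\Pi_{F'})\le\delta\sqrt{\tr Q}.
\]
For the operator norm, at most $6/\delta^4$ matrix--vector queries achieve the same.
\end{lemma}

\begin{proof}
We may assume $\tr Q=1$. In the general case, query the eigenvectors of $Q$ with eigenvalue above $\delta^2/k$. Then $\Pi_{F'}Q\Pi_{F'}\preceq(\delta^2/k)I$, and $\ell$ is monotone by Jensen's inequality.

In the matrix case, let $G\sim N(0,Q)$. The matrices $\E GG^T$ and $\E G^TG$ have trace $1$. Query $x^Tu$ for the eigenvectors $u$ of the first, and $xv$ for the eigenvectors $v$ of the second, whose eigenvalues exceed $\delta^4/3$.

Write $G'=\Pi_{F'}G=\sum_ih_iB_i$, with independent standard Gaussians $h_i$. Both $\sum_iB_iB_i^T$ and $\sum_iB_i^TB_i$ have trace at most $1$ and operator norm at most $\delta^4/3$. Wick's formula gives
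\[
\E\|G'\|_\op^4\le\E\tr(G'G'^T)^2=\Bigl\|\sum_iB_iB_i^T\Bigr\|_\HS^2+\Bigl\|\sum_iB_i^TB_i\Bigr\|_\HS^2+\sum_{i,j}\tr\bigl((B_iB_j^T)^2\bigr).
\]
The last sum is at most $\sum_{i,j}\|B_iB_j^T\|_\HS^2=\|\sum_iB_i^TB_i\|_\HS^2$. So the total is at most $\delta^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:junta}]
We treat all cases together. For a Lipschitz function put $L=1$, and for a set put $f=1_A$. Define
\[
D=\lceil(32L/\eps)^2\rceil,\qquad p=\sum_{d\le D}f_d,\qquad\tau=L^{-1}(\eps/8)^8e^{-48D}.
\]
For a Lipschitz function, $\|f-p\|_2\le D^{-1/2}\le\eps/32$. For a set, \eqref{eq:tail} and Lemma~\ref{lem:mink} give $\|f-p\|_2^2\le\eps/32$.

\emph{Step 1: splitting the gradient.} Let $u=P_{1/e}f$. In both cases $\|\nabla u\|_2\le1$ and $\E\|\nabla u\|_*\le L$. For sets this uses \eqref{eq:mehler} and Lemma~\ref{lem:mink}. We have
\[
\nabla p=\sum_{d=1}^De^d(\nabla u)_{d-1},
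\]
so $\|\nabla p\|_2\le e^D$. The seminorm
\[
\NN(Y):=\inf\bigl\{\tau\,\E\|Y'\|_*+\|Y''\|_2:\ Y=Y'+Y''\bigr\}
\]
satisfies the hypotheses of Lemma~\ref{lem:proj} with $a=1$, and $\NN(\nabla u)\le\tau L$. Hence
\[
\NN(\nabla p)\le\sum_{d=1}^De^d3^{d-1}\sqrt{\tau L}<9^D\sqrt{\tau L}.
\]
Fix a decomposition $\nabla p=Y'+Y''$ with $\tau\,\E\|Y'\|_*+\|Y''\|_2\le9^D\sqrt{\tau L}$. For the history $\HH$ at any stage, put
\[
b=\E[|\nabla p|^2\mid\HH]^{1/2},\qquad
\eta=\tau\,\E[\|Y'\|_*\mid\HH]+\E[|Y''|^2\mid\HH]^{1/2}+2\sqrt\tau\,b.
\]
Then
\begin{equation}\label{eq:budget}
\E b\le e^D,\qquad\E\eta\le3\cdot9^D\sqrt{\tau L}.
\end{equation}

\emph{Step 2: one round.} Condition on $\HH$, and let $q$ be $p$ regarded as a polynomial in $\Pi_Fx$. Its gradient is $\Pi_F\nabla p$. Make the queries of Lemma~\ref{lem:query} for $Q=Q(\nabla q)$ and $\delta=\tau^2$. The matrix $Q'=\Pi_{F'}Q\Pi_{F'}$ then satisfies $\tr Q'\le b^2$ and $\ell(Q')\le\tau^2b$.

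Let $\bar q$ be the function on $F'$ obtained by averaging $q$ over the newly queried directions. Its gradient is a conditional expectation of $\Pi_{F'}\nabla p$, so $Q(\nabla\bar q)\preceq Q'$. A vector of law $N(0,Q')$ lies in $F'$, so its inner products with $\Pi_{F'}\nabla p$ and with $\nabla p$ agree. Apply Lemma~\ref{lem:gamma} under the conditional law, with $\lambda=1/\tau$ in part (iii). This gives
\[
\Gamma_{Q(\nabla\bar q)}(\nabla\bar q)\le\Gamma_{Q'}(\nabla\bar q)\le\Gamma_{Q'}(\nabla p)\le b\eta.
\]
By Lemma~\ref{lem:level},
\begin{equation}\label{eq:top}
\|\bar q_j\|_2\le e^{3D}b^{3/4}\eta^{1/4},\qquad1\le j\le D.
\end{equation}

\emph{Step 3: the degree drops.} After $r$ rounds, let $\xi_r$ be the conditional $L^2$ distance from $q$ to the polynomials on $F$ of degree at most $D-r$. Thus $\xi_0=0$. For $r<D$, put $j=D-r$ and write
\[
q=\bigl(q_{<j}+q_j-\bar q_j\bigr)+\bar q_j+q_{>j}.
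\]
Expand in the Hermite basis of an orthonormal basis of $F$ that extends one of $F'$. Then $\bar q_j$ consists of exactly those terms of $q_j$ that involve only directions of $F'$. So once the new answers are fixed, the expression in parentheses has degree at most $j-1$ on $F'$. It follows that
\[
\E[\xi_{r+1}\mid\HH]\le\|q_{>j}\|_2+\|\bar q_j\|_2=\xi_r+\|\bar q_j\|_2.
\]
Sum over the $D$ rounds, and use \eqref{eq:top}, H\"older's inequality and \eqref{eq:budget}. This gives
\[
\E\xi_D\le D\,e^{3D}e^{3D/4}(3\cdot9^D)^{1/4}(\tau L)^{1/8}\le e^{6D}(\tau L)^{1/8}=\eps/8.
\]

Now $\xi_D$ is the conditional standard deviation of $p$ given all the answers. So the conditional mean $\tilde p$ satisfies $\E|p-\tilde p|\le\eps/8$. For a Lipschitz function, output $\tilde p$; the mean error is less than $\eps$. For a set, output $1_{\{\tilde p\ge1/2\}}$. The error probability is at most
\[
\PP(|f-p|\ge1/4)+\PP(|p-\tilde p|\ge1/4)\le16\cdot\frac\eps{32}+4\cdot\frac\eps8=\eps.
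\]
The algorithm has $D$ rounds. It uses at most $Dk\tau^{-4}\le e^{CD}k$ linear queries, or at most $6D\tau^{-8}\le e^{CD}$ matrix--vector queries.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara (2000). \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford Univ. Press.

\bibitem{AG} M. A. Arcones and E. Gin\'e (1993). On decoupling, series expansions, and tail behavior of chaos processes. \emph{J. Theoret. Probab.} \textbf{6} 101--122.

\bibitem{Arv} W. Arveson (1975). Interpolation problems in nest algebras. \emph{J. Funct. Anal.} \textbf{20} 208--233.

\bibitem{BR} M. Bena\"im and R. Rossignol (2008). Exponential concentration for first passage percolation through modified Poincar\'e inequalities. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{44} 544--573.

\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm (1999). Noise sensitivity of Boolean functions and applications to percolation. \emph{Publ. Math. IH\'ES} \textbf{90} 5--43.

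\bibitem{Bou} R. Bouyrie (2017). An unified approach to the Junta theorem for discrete and continuous models. arXiv:1702.00753.

\bibitem{Cha} S. Chatterjee (2014). \emph{Superconcentration and Related Topics}. Springer.

\bibitem{CL} D. Cordero-Erausquin and M. Ledoux (2012). Hypercontractive measures, Talagrand's inequality, and influences. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. \textbf{2050} 169--189. Springer.

\bibitem{DKW} C. Davis, W. M. Kahan and H. F. Weinberger (1982). Norm-preserving dilations and their applications to optimal error bounds. \emph{SIAM J. Numer. Anal.} \textbf{19} 445--469.

\bibitem{DNOS} A. De, S. Nadimpalli, R. O'Donnell and R. A. Servedio (2024). Sparsifying suprema of Gaussian processes. Preprint.

\bibitem{Eld} R. Eldan (2018). Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations. \emph{Geom. Funct. Anal.} \textbf{28} 1548--1596.

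\bibitem{EG} R. Eldan and R. Gross (2022). Concentration on the Boolean hypercube via pathwise stochastic analysis. \emph{Invent. Math.} \textbf{230} 935--994.

\bibitem{FS} D. Falik and A. Samorodnitsky (2007). Edge-isoperimetric inequalities and influences. \emph{Combin. Probab. Comput.} \textbf{16} 693--712.

\bibitem{Fri} E. Friedgut (1998). Boolean functions with low average sensitivity depend on few coordinates. \emph{Combinatorica} \textbf{18} 27--35.

\bibitem{GN} P. Gordan and M. Noether (1876). Ueber die algebraischen Formen, deren Hesse'sche Determinante identisch verschwindet. \emph{Math. Ann.} \textbf{10} 547--568.

\bibitem{HM} U. Haagerup and M. Musat (2007). On the best constants in noncommutative Khintchine-type inequalities. \emph{J. Funct. Anal.} \textbf{250} 588--624.

\bibitem{HP} U. Haagerup and G. Pisier (1993). Bounded linear operators between $C^*$-algebras. \emph{Duke Math. J.} \textbf{71} 889--925.

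\bibitem{KKL} J. Kahn, G. Kalai and N. Linial (1988). The influence of variables on Boolean functions. In \emph{Proc. 29th FOCS} 68--80.

\bibitem{KMS} N. Keller, E. Mossel and A. Sen (2012). Geometric influences. \emph{Ann. Probab.} \textbf{40} 1135--1166.

\bibitem{KMS2} N. Keller, E. Mossel and A. Sen (2014). Geometric influences II: Correlation inequalities and noise sensitivity. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{50} 1121--1139.

\bibitem{Led} M. Ledoux (1994). Semigroup proofs of the isoperimetric inequality in Euclidean and Gauss space. \emph{Bull. Sci. Math.} \textbf{118} 485--510.

\bibitem{LP} F. Lust-Piquard and G. Pisier (1991). Non commutative Khintchine and Paley inequalities. \emph{Ark. Mat.} \textbf{29} 241--260.

\bibitem{Mad} W. Mader (1973). Grad und lokaler Zusammenhang in endlichen Graphen. \emph{Math. Ann.} \textbf{205} 9--11.

\bibitem{MRV} S. Muirhead, A. Rivera and H. Vanneuville, with an appendix by L. K\"ohler-Schindler (2020). The phase transition for planar Gaussian percolation models without FKG. arXiv:2010.11770.

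\bibitem{Nad} S. Nadimpalli (2026). Optimal sparsification of Gaussian processes. arXiv:2606.19763.

\bibitem{PV} G. Paouris and P. Valettas (2018). Dichotomies, structure, and concentration in normed spaces. \emph{Adv. Math.} \textbf{332} 438--464.

\bibitem{Par} S. Parrott (1978). On a quotient norm and the Sz.-Nagy--Foia\c s lifting theorem. \emph{J. Funct. Anal.} \textbf{30} 311--328.

\bibitem{Pis} G. Pisier (1982). Holomorphic semi-groups and the geometry of Banach spaces. \emph{Ann. of Math. (2)} \textbf{115} 375--392.

\bibitem{RV} A. Rivera and H. Vanneuville (2020). The critical threshold for Bargmann--Fock percolation. \emph{Ann. H. Lebesgue} \textbf{3} 169--215.

\bibitem{Tal} M. Talagrand (1994). On Russo's approximate zero--one law. \emph{Ann. Probab.} \textbf{22} 1576--1587.

\bibitem{Tik} K. Tikhomirov (2018). Superconcentration, and randomized Dvoretzky's theorem for spaces with 1-unconditional bases. \emph{J. Funct. Anal.} \textbf{274} 121--151.

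\end{thebibliography}
\end{document}
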